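\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\NN}{\mathbb{N}}
\newcommand{\sph}{\mathbb{S}}\newcommand{\p}{\partial}
\newcommand{\HH}{\mathcal{H}}\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\lr}[1]{\langle #1\rangle}\newcommand{\lesa}{\lesssim}
\newcommand{\wto}{\rightharpoonup}\newcommand{\eps}{\epsilon}

\begin{document}

\title[No type II blow-up for DKG]{Absence of type II blow-up and a sharp scattering criterion for the Dirac-Klein-Gordon system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a solution of the massive Dirac-Klein-Gordon system in dimension $1+3$ is global if it stays bounded in the critical Sobolev space with any positive amount of angular regularity. It scatters if and only if its charge leaves every bounded set. No smallness, symmetry or space-time bound is assumed. The proof rests on a rigidity theorem for non-radiating solutions of the massless system, in which a Carleman estimate takes the place of a virial identity.
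\end{abstract}
\maketitle

\section{Introduction}
Let $M,m>0$. We study the Dirac-Klein-Gordon system
\begin{equation}\label{dkg}
\begin{split}
-i\gamma\cdot\p\psi+M\psi&=\phi\psi,\\
\Box\phi+m^2\phi&=\overline{\psi}\psi,
\end{split}
\end{equation}
with unknowns $\psi:\RR^{1+3}\to\CC^4$ and $\phi:\RR^{1+3}\to\RR$. Here $\p=(\p_t,\nabla)$, $\gamma=(\gamma^0,\dots,\gamma^3)$ are the Dirac matrices, $\overline\psi=\psi^\dagger\gamma^0$ and $\Box=\p_t^2-\Delta$. The charge $\|\psi(t)\|_{L^2}^2$ is conserved and scaling-critical, while the conserved energy has no sign. This paper determines when a large solution that is bounded in the critical norm continues, and when it scatters.

In two space dimensions the charge is subcritical and large solutions are global \cite{GP}. In three dimensions, local well-posedness holds at every regularity above $L^2\times H^{1/2}\times H^{-1/2}$ \cite{DFS}. Small solutions scatter in subcritical spaces if $2M>m$ \cite{BH}, and in critical spaces with angular regularity \cite{Wang,CHt}. Large global solutions are known for special data, for instance near the Majorana class \cite{CHm}, or for a large scalar field and a small massless spinor \cite{CDLZ}. See \cite{Borges} for a recent account of the literature.

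The starting point here is the conditional result of Candy and Herr \cite{CH}. Write $u=(\psi,\phi,\p_t\phi)$ and
\[
\HH_\sigma=H^0_\sigma\times H^{\frac12}_\sigma\times H^{-\frac12}_\sigma,
\]
where $H^s_\sigma$ consists of the functions with $\sigma$ angular derivatives in $H^s(\RR^3)$. They proved that a solution which is bounded in $\HH_\sigma$, $\sigma>0$, is global and scatters, provided that an $L^4_{t,x}$ norm of $\lr{\nabla}^{-1/2}\psi$ is finite. This left open whether a bounded solution can cease to exist in finite time, which is called type II blow-up. We show that it cannot. We also replace the space-time bound in the scattering statement by a weak condition that is both necessary and sufficient. Let $S(t)$ denote the free evolution.

\begin{theorem}\label{thm:main}
Let $M,m,\sigma>0$, and let $u\in C([0,T),\HH_\sigma)$ be a forward maximal solution of \eqref{dkg} with
\begin{equation}\label{bdd}
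A=\sup_{0\le t<T}\|u(t)\|_{\HH_\sigma}<\infty.
\end{equation}
Then $T=\infty$. Moreover, the following are equivalent.
\begin{enumerate}
\item[(i)] The solution scatters, that is, $S(-t)u(t)$ converges in $\HH_\sigma$ as $t\to\infty$.
\item[(ii)] For every $R>0$ we have $\int_{|x|\le R}|\psi(t,x)|^2dx\to0$ as $t\to\infty$.
\item[(iii)] $\psi(t)\wto0$ weakly in $L^2$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

The same holds backward in time. Conditions (i)--(iii) can fail, as the standing waves of \cite{EGS} show. The theorem does not settle unconditional global regularity: it remains possible that the norm in \eqref{bdd} becomes unbounded in finite time. The case $\sigma=0$ is also not covered.

For symmetric data, conservation of charge removes the hypothesis on the spinor, as in \cite[Corollary 1.2]{CH}.

\begin{corollary}\label{cor:rad}
Let $\psi(0)\in L^2$ lie in the lowest partial wave subspace, and let $(\phi,\p_t\phi)(0)\in H^{1/2}\times H^{-1/2}$ be radial. If $(\phi,\p_t\phi)$ is bounded in $H^{1/2}\times H^{-1/2}$ on the forward maximal interval, then the solution is forward global, and it scatters if and only if $\psi(t)\wto0$.
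\end{corollary}

The main new ingredient is a Liouville theorem for the massless system.

\begin{theorem}\label{thm:rigid}
Let $(\psi,\phi)$ be a smooth solution of \eqref{dkg} with $M=m=0$ on $\RR\times(\RR^3\setminus\{0\})$. Suppose that $\sup_t(\|\psi(t)\|_{L^2}+\|\phi(t)\|_{L^3})<\infty$ and that, for all space-time multi-indices $\alpha$,
\begin{equation}\label{symbol}
|\p^\alpha\psi(t,x)|\le C_\alpha|x|^{-\frac32-|\alpha|},\qquad
|\p^\alpha\phi(t,x)|\le C_\alpha|x|^{-1-|\alpha|}.
\end{equation}
Then $\psi=0$ and $\phi=0$.
\end{theorem}

The bounds \eqref{symbol} express the absence of radiation: the wave $g(t-|x|)/|x|$ obeys them only if $g$ is constant. They allow scale-invariant singularities on the line $x=0$, and they require no compactness of the orbit. We can therefore apply Theorem \ref{thm:rigid} to arbitrary weak limits of rescaled solutions, and we need neither a profile decomposition nor a minimal counterexample. The usual way to show that such a limit is stationary is a virial identity, but for \eqref{dkg} this has no sign. Instead we prove that the time derivative decays to high order at spatial infinity, and then that it vanishes. A Pohozaev identity excludes the stationary solutions.

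The outline of concentration followed by rigidity is that of Kenig and Merle \cite{KM}. The idea that non-radiating solutions should be stationary is central to the work of Duyckaerts, Kenig and Merle on the radial energy-critical wave equation \cite{DKM}. Unique continuation was combined with a bounded critical norm by Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS}. For waves, unique continuation from infinity is developed in \cite{ASS,AS}. Our Carleman estimate is a variant of the classical one for the Helmholtz operator \cite[Proposition 14.7.1]{Ho}. The splitting into incoming and outgoing waves, and scattering criteria in terms of local decay, appear in Tao's work on the radial Schr\"odinger equation \cite{Tao}. All nonlinear estimates at critical regularity are taken from \cite{CH}.

Section \ref{sec:not} fixes notation. Section \ref{sec:loc} recalls the results of \cite{CH} and derives a continuation criterion and a local theory away from the origin. In Section \ref{sec:proof} we deduce Theorem \ref{thm:main} and Corollary \ref{cor:rad} from Theorem \ref{thm:rigid} and a regularity result, Theorem \ref{thm:reg}. Section \ref{sec:prelim} contains two linear lemmas. Theorem \ref{thm:reg} is proved in Section \ref{sec:reg}, and Theorem \ref{thm:rigid} in Section \ref{sec:rigid}.

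\section{Notation and Function Spaces}\label{sec:not}
Numbered references to \cite{CH} are to the first arXiv version. Solutions are strong solutions in the sense of \cite[Definition 3.1]{CH}, that is, locally uniform limits of classical solutions. We put
\[
\sigma_0=\tfrac12\min\{\sigma,\tfrac12\}.
\]
Implicit constants may depend on $M,m,\sigma$ and $A$.

Fix $\zeta\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\ZZ}\zeta(2^js)=1$ for $s>0$. Let $P_\lambda=\zeta(|D|/\lambda)$ for dyadic $\lambda\ge2$, and let $P_1$ be the remaining low frequency part. For dyadic $N\ge1$, let $H_N$ be the smooth projection onto spherical harmonics of degree $\approx N$, and set $\|f\|_{H^s_\sigma}^2=\sum_NN^{2\sigma}\|H_Nf\|_{H^s}^2$. The operators $H_N$ are uniformly bounded on $L^p$, $1\le p\le\infty$, and commute with rotation invariant scalar operators. The group $S(t)$ is uniformly bounded on $\HH_\sigma$.

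For $u=(\psi,\phi,\dot\phi)$ let $\phi_+=\phi+i(m^2-\Delta)^{-1/2}\dot\phi$ and $u^\sharp=(\psi,\lr{\nabla}^{1/2}\phi_+)$. We identify $\psi$ with $(\psi,0,0)$. For an interval $I$ define
\[
\|u\|_{D_\sigma(I)}^2=\sum_NN^{2\sigma}\|\lr{\nabla}^{-\frac12}H_Nu^\sharp\|_{L^4(I\times\RR^3)}^2.
\]
Let $F_\sigma(I)$ be the space $\mathbf F^{0,\sigma}_M(I)\times\mathbf V^{1/2,\sigma}_{+,m}(I)$ of \cite[Section 2]{CH} for the pair $(\psi,\phi_+)$. We write $D=D_{\sigma_0}$ and $F=F_{\sigma_0}$. We use the following facts from \cite[Section 2 and Lemma 5.2]{CH}. The norm of $F_\sigma(I)$ is subadditive in $I$, and
\begin{gather}
\|S(t)f\|_{F_\sigma}\lesa\|f\|_{\HH_\sigma},\qquad
\|u\|_{L^\infty_t\HH_\sigma}+\|u\|_{D_\sigma}\lesa\|u\|_{F_\sigma},\qquad
\|u\|_{F_\sigma}^2\approx\sum_\lambda\|P_\lambda u\|_{F_\sigma}^2,\notag\\
\|H_NP_\lambda u^\sharp\|_{L^3_tL^6_x}\lesa\lambda^{\frac23}N^{-\sigma_0}\|u\|_F,\qquad
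\|H_NP_\lambda u^\sharp\|_{L^{7/2}_{t,x}}\lesa\lambda^{\frac5{14}}N\|u\|_F.\label{stri}
\end{gather}

We measure concentration at frequency $\lambda$ by
\[
\omega_\lambda(f,x)=\lambda^{-\frac32}|P_\lambda\psi(x)|+\lambda^{-1}|P_\lambda\phi(x)|+\lambda^{-2}|P_\lambda\dot\phi(x)|,\qquad
\omega_\lambda(f)=\sup_x\omega_\lambda(f,x),
\]
where $f=(\psi,\phi,\dot\phi)$. Angular regularity confines concentration to the origin.

\begin{lemma}\label{lem:point}
We have $\omega_\lambda(f,x)\lesa\lr{\lambda x}^{-\sigma_0}\|f\|_{\HH_{2\sigma_0}}$. If $f=0$ on $\{|x|<R\}$, then $\omega_\lambda(f)\lesa\lr{\lambda R}^{-\sigma_0}\|f\|_{\HH_{2\sigma_0}}$.
\end{lemma}
\begin{proof}
By Bernstein's inequality we may assume $\lambda|x|\ge4$ in the first claim. The Sobolev embedding on $\sph^2$ and H\"older's inequality give
\[
\|g\|_{L^2(B(x,\rho))}\lesa(\rho/|x|)^{2\sigma_0}\|g\|_{H^0_{2\sigma_0}},\qquad\rho\le|x|/2.
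\]
Let $g$ be a component of $P_\lambda f$. It is reproduced by a Schwartz kernel at scale $\lambda^{-1}$, so
$\lambda^{-3/2}|g(x)|\lesa\|g\|_{L^2(B(x,\rho))}+(\lambda\rho)^{-1}\|g\|_{L^2}$.
Take $\rho=(|x|/\lambda)^{1/2}$. For the second claim, use the first if $|x|\ge R/2$, and the rapid decay of the kernel of $P_\lambda$ if $|x|<R/2$.
\end{proof}

\begin{lemma}\label{lem:refined}
There is $\eps_0>0$ such that, if $\|u\|_{F(I)}+\|u\|_{L^\infty(I,\HH_{2\sigma_0})}\le B$, then
\[
\|P_\lambda u\|_{D(I)}\lesa_B\min\Big\{(\lambda|I|)^{\frac14},\ \sup_{t\in I}\omega_\lambda(u(t))^{\eps_0}\Big\}.
\]
\end{lemma}
\begin{proof}
The first bound follows from the inequalities of Bernstein and H\"older. Let $v=H_NP_\lambda u^\sharp$ and $\omega=\sup_I\omega_\lambda(u(t))$. By \eqref{stri},
\[
\|v\|_{L^4}\le\|v\|_{L^3_tL^6_x}^{\frac34}\|v\|_{L^\infty_tL^2_x}^{\frac14}\lesa_B\lambda^{\frac12}N^{-\frac54\sigma_0},\qquad
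\|v\|_{L^4}\le\|v\|_{L^{7/2}}^{\frac78}\|v\|_{L^\infty}^{\frac18}\lesa_B\lambda^{\frac12}N\omega^{\frac18}.
\]
Take a geometric mean with small weight on the second estimate, and sum in $N$.
\end{proof}

For $\mu>0$ define the scaling
\[
\Lambda_\mu(\psi,\phi,\dot\phi)(x)=\big(\mu^{\frac32}\psi(\mu x),\ \mu\phi(\mu x),\ \mu^2\dot\phi(\mu x)\big).
\]
If $u$ solves \eqref{dkg}, then $\Lambda_\mu u(t_0+\mu t)$ solves the system with masses $\mu M,\mu m$. For $\mu\ge0$, let $S^\mu(t)$ be the free evolution for these masses. Define $\HH^\mu_\sigma$ like $\HH_\sigma$, with $1-\Delta$ replaced by $\mu^2-\Delta$. Then $\Lambda_\mu:\HH_\sigma\to\HH_\sigma^\mu$ is an isometry, and $\HH^0_0=L^2\times\dot H^{1/2}\times\dot H^{-1/2}$. With $\mu$ understood, set
\[
\|f\|_{s,R}=\|\lr{R\nabla}^sf\|_{\HH^\mu_{\sigma_0}}.
\]
Let $\mc A_R=\{R/64\le|x|\le64R\}$. Fix smooth radial cutoffs $\chi_R=\chi(\cdot/R)$ and $\tilde\chi_R=\tilde\chi(\cdot/R)$ as follows. The function $\chi$ is supported in $\mc A_1$ and equals $1$ for $\frac1{32}\le|x|\le32$. The function $\tilde\chi$ is supported in $\{\frac1{16}\le|x|\le16\}$ and equals $1$ for $\frac18\le|x|\le8$. Multiplication by these cutoffs is bounded on $\HH^\mu_{2\sigma_0}$ and in the norms $\|\cdot\|_{s,R}$, $s\ge0$, uniformly in $\mu$ and $R$. On functions supported in $\mc A_R$, each of these norms is uniformly equivalent to its $\mu=0$ version when $\mu R\le1$.

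\section{Local theory for the Dirac-Klein-Gordon system}\label{sec:loc}
Write Duhamel's formula as $u=S(t-t_0)u(t_0)+\mc B(u,u)$. Here $\mc B$ is real bilinear, and each of its terms contains at least one spinor factor. We need two results of Candy and Herr. The first consists of the three frequency localised estimates at the start of \cite[Section 7.2]{CH}, summed over angular frequencies as is done there, and restricted to intervals by \cite[Lemma 2.1]{CH}.

\begin{theorem}[\cite{CH}]\label{thm:bil}
There are $\delta,\theta\in(0,1)$ such that, for any interval $I\ni t_0$ and with $[u]=\|u\|_{D(I)}^\theta\|u\|_{F(I)}^{1-\theta}$,
\[
\|P_{\lambda_0}\mc B(P_{\lambda_1}u,P_{\lambda_2}v)\|_{F(I)}\lesa\Big(\frac{\min_j\lambda_j}{\max_j\lambda_j}\Big)^\delta[P_{\lambda_1}u]\,[P_{\lambda_2}v].
\]
\end{theorem}

The left side vanishes unless the two largest frequencies are comparable. Summing with Young's inequality gives
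\begin{equation}\label{bil}
\|\mc B(u,u)\|_{F(I)}\lesa\sup_\lambda\|P_\lambda\psi\|_{D(I)}^\theta\,\|u\|_{F(I)}^{2-\theta}.
\end{equation}

\begin{theorem}[{\cite[Theorems 3.3, 3.4 and Section 4.1]{CH}}]\label{thm:lwp}
The following hold for every $\sigma>0$.
\begin{enumerate}
\item[(i)] There is $C_0$, and for each $B>0$ there is $\alpha>0$, with the following property. If $\|f\|_{\HH_\sigma}\le B$, $t_0\in I$ and $\|S(t-t_0)f\|_{D_\sigma(I)}\le\alpha$, then Picard iteration yields the unique solution on $I$ with $u(t_0)=f$. It satisfies $\|u\|_{F_\sigma(I)}\le C_0B$, depends Lipschitz continuously on $f$, and retains any higher Sobolev regularity of $f$.
\item[(ii)] If $u$ is a bounded $\HH_\sigma$-solution on $[t_0,T)$ and $\|\psi\|_{D_\sigma([t_0,T))}<\infty$, then $S(-t)u(t)$ converges in $\HH_\sigma$ as $t\to T$.
\end{enumerate}
\end{theorem}

We first show that concentration is the only obstruction to continuation.

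\begin{proposition}\label{prop:crit}
Let $u$ be an $\HH_\sigma$-solution on $[0,T)$ satisfying \eqref{bdd} and
\begin{equation}\label{noconc}
\lim_{\lambda\to\infty}\ \sup_{0\le t<T}\omega_\lambda(u(t))=0.
\end{equation}
Suppose that $T<\infty$, or that $T=\infty$ and $\psi(t)\wto0$. Then $S(-t)u(t)$ converges in $\HH_\sigma$ as $t\to T$.
\end{proposition}
\begin{proof}
Let $\eta>0$. Choose $\lambda_*$ so that $\omega_\lambda(\psi(t))\le\eta$ for all $\lambda>\lambda_*$ and all $t$. If $T<\infty$, choose $t_0<T$ with $\lambda_*(T-t_0)\le\eta$. Otherwise $P_\lambda\psi(t)\to0$ locally uniformly for each $\lambda$, and hence uniformly by Lemma \ref{lem:point}. In this case choose $t_0$ so that $\omega_\lambda(\psi(t))\le\eta$ for all $\lambda$ and all $t\ge t_0$.

Enlarge $C_0$ so that $\|S(t)f\|_F\le C_0\|f\|_{\HH_{\sigma_0}}$. By Lemma \ref{lem:refined} and \eqref{bil}, if $\eta$ is small then
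\[
\|u\|_{F([t_0,t))}\le3C_0A\quad\Longrightarrow\quad\|u\|_{F([t_0,t))}\le2C_0A.
\]
By Theorem \ref{thm:lwp}(i), every time in $[t_0,T)$ has a neighbourhood on whose subintervals the $F$ norm of $u$ is at most $C_0A$. Subadditivity and a connectedness argument show that the bound $2C_0A$ holds for all $t<T$. Hence $\psi\in D([t_0,T))$. By Theorem \ref{thm:lwp}(ii), $S(-t)u(t)$ converges in $\HH_{\sigma_0}$ to some $u_+$, and $u_+\in\HH_\sigma$ by \eqref{bdd}.

It remains to recover the full angular regularity. Choose $t_1<T$ so that $\|S(t)u_+\|_{D_\sigma([t_1,T))}$ is small, and let $s_n\to T$. Let $v_n$ be the $\HH_\sigma$-solution on $[t_1,s_n]$ with $v_n(s_n)=S(s_n)u_+$. The $v_n$ are bounded in $D_\sigma([t_1,s_n])$. Since $u(s_n)-v_n(s_n)\to0$ in $\HH_{\sigma_0}$, Lipschitz dependence gives $\sup_{[t_1,s_n]}\|u-v_n\|_{\HH_{\sigma_0}}\to0$. Fatou's lemma yields $\psi\in D_\sigma([t_1,T))$, and Theorem \ref{thm:lwp}(ii) completes the proof.
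\end{proof}

Away from the origin, the lifespan depends only on the norm of the data, and the nonlinear part of the solution is smoother than the data. For $\mu>0$, let $\mc N^\mu(t)f$ be the solution with masses $\mu M,\mu m$ and data $f$, minus $S^\mu(t)f$.

\begin{proposition}\label{prop:ext}
There is $\eps>0$, and for each $B>0$ there is $\tau\in(0,\frac1{128})$, with the following property. Let $\mu,R>0$, and let $f$ be supported in $\mc A_R$ with $\|f\|_{\HH^\mu_{2\sigma_0}}\le B$. Then $\mc N^\mu(t)f$ is defined for $|t|\le\tau R$, and for these $t$ we have:
\begin{enumerate}
\item[(i)] $\|\mc N^\mu(t)f\|_{\eps,R}\lesa_B1$.
\item[(ii)] If $\mu R\le1$, $s\ge0$ and $\|f\|_{s,R}\le K$, then $\|\mc N^\mu(t)f\|_{s+\eps,R}\lesa_{B,s,K}1$.
\item[(iii)] Let $R$ be fixed and $\mu_n\to0$. If $f_n,g_n$ satisfy the hypotheses with $\mu=\mu_n$ and $f_n-g_n\to0$ in distributions, then $\|\mc N^{\mu_n}(t)f_n-\mc N^{\mu_n}(t)g_n\|_{0,R}\to0$.
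\end{enumerate}
\end{proposition}
\begin{proof}
By scaling we may take $\mu=1$. Let $I=[-\tau R,\tau R]$, $u_L=S(t)f$ and $b_\lambda=\min\{\lambda R,(\lambda R)^{-1}\}$. On $I$, the free solution $u_L$ vanishes for $|x|<R/128$. Lemmas \ref{lem:point} and \ref{lem:refined} give
\[
\|P_\lambda u_L\|_{D(I)}\lesa_B\min\{(\tau\lambda R)^{\frac14},\lr{\lambda R}^{-\sigma_0\eps_0}\}.
\]
Consequently, for a sufficiently small $\eps\in(0,\delta/2)$,
\begin{equation}\label{env}
\|P_\lambda u_L\|_{D(I)}\lesa[P_\lambda u_L]\lesa_B\tau^\eps b_\lambda^{3\eps}.
\end{equation}
In particular, Theorem \ref{thm:lwp}(i) applies in $\HH_{\sigma_0}$ when $\tau$ is small.

For non-negative sequences $y,z$, let
\[
\Sigma_{\lambda_0}(y,z)=\sum_{\lambda_1,\lambda_2}\Big(\frac{\min_j\lambda_j}{\max_j\lambda_j}\Big)^\delta y_{\lambda_1}z_{\lambda_2},
\]
where the sum is over those triples whose two largest entries are comparable. We have $\sum_\lambda b_\lambda^{2\eps}\lesa1$ and $b_{\lambda_1}\le(\lambda_1/\lambda_0)b_{\lambda_0}$ for $\lambda_1\ge\lambda_0$. Therefore $\Sigma_\lambda(b^{2\eps},b^{2\eps})\lesa b_\lambda^{2\eps}$. Set
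\[
\|v\|_Z=\sup_\lambda b_\lambda^{-2\eps}\|P_\lambda v\|_{F(I)}.
\]
By Theorem \ref{thm:bil} and \eqref{env}, the map $v\mapsto\mc B(u_L+v,u_L+v)$ is a contraction on $\{\|v\|_Z\le\tau^\eps\}$ for small $\tau$. Its fixed point is $v=\mc N^1(\cdot)f$, and (i) follows.

For (ii), let $z_\lambda=[P_\lambda u_L]+\|P_\lambda v\|_{F(I)}$, so that $z_\lambda\lesa b_\lambda^{2\eps}$. Suppose also that $z_\lambda\lesa(\lambda R)^{-s'}$ for $\lambda R\ge1$, where $s'\ge0$. Then for $\lambda R\ge1$,
\[
\|P_\lambda v\|_{F(I)}\lesa\Sigma_\lambda(z,z)\lesa(\lambda R)^{-s'}\sum_{\lambda'\lesa\lambda}\Big(\frac{\lambda'}{\lambda}\Big)^\delta(\lambda'R)^{-2\eps}+\sum_{\lambda'\gtrsim\lambda}(\lambda'R)^{-s'-2\eps}\lesa(\lambda R)^{-s'-2\eps}.
\]
Since $[P_\lambda u_L]\lesa K(\lambda R)^{-s}$, we may replace $s'$ by $\min\{s,s'+2\eps\}$. Starting from $s'=0$, we reach $s'=s$ in finitely many steps. This proves (ii).

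For two data $f,g$, the contraction estimate and \eqref{env} give
\[
\|\mc N^1f-\mc N^1g\|_Z\lesa\sup_\lambda b_\lambda^{-2\eps}[P_\lambda S(t)(f-g)]\lesa\sup_\lambda\min\big\{b_\lambda^\eps,\ b_\lambda^{-2\eps}\|P_\lambda(f-g)\|_{\HH_{\sigma_0}}\big\}.
\]
In (iii), the functions $f_n-g_n$ have a fixed compact support, so their Fourier transforms tend to zero locally uniformly. By interpolation with the bound $B$, their restrictions to any compact frequency annulus tend to zero in $\HH^{\mu_n}_{\sigma_0}$. After rescaling, the right side above therefore tends to zero.
\end{proof}

From now on we fix $B=CA$ with $C$ large, and the corresponding $\tau$. Let $v$ be a solution with masses $\mu M,\mu m$ that is bounded by $A$ in $\HH^\mu_{2\sigma_0}$. If $|h|\le\tau R$ and $v$ is defined at $t$ and $t+h$, then finite speed of propagation gives
\begin{equation}\label{fsp}
\tilde\chi_R\big(v(t+h)-S^\mu(h)v(t)\big)=\tilde\chi_R\,\mc N^\mu(h)\big(\chi_Rv(t)\big).
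\end{equation}
This holds for classical solutions, and it passes to strong solutions by Theorem \ref{thm:lwp}(i).

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:rad}}\label{sec:proof}
\subsection{Blow-up limits}
Let $u$ be as in Theorem \ref{thm:main}, with $T\le\infty$, and put $u(t)=0$ for $t\ge T$. Given $t_n\to T$ and $\mu_n\to0$, set
\[
u_n(t)=\Lambda_{\mu_n}u(t_n+\mu_nt),\qquad T_n=(T-t_n)/\mu_n.
\]
Pass to a subsequence so that $T_n\to T'\in[-\infty,\infty]$. The left endpoint $-t_n/\mu_n$ of the interval of definition tends to $-\infty$.

The functions $u_n(t)$ are bounded in $\HH^{\mu_n}_{2\sigma_0}$, and hence in $L^2\times L^3\times H^{-1/2}$. By the equations, $\p_tu_n$ is bounded in $H^{-3}_{\rm loc}$ for $t<T_n$. If $T<\infty$, the same argument shows that $u(t)$ has a weak limit $u_T\in\HH_\sigma$ as $t\uparrow T$. The jump of $u_n$ at $T_n$ is then $-\Lambda_{\mu_n}u_T$, which tends to zero in distributions. By the Arzel\`a-Ascoli theorem, along a further subsequence,
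\[
u_n(t)\to U(t)\quad\text{in distributions, for every }t\in\RR.
\]
The limit $U$ is weakly continuous, satisfies $\|U(t)\|_{\HH^0_{2\sigma_0}}\le A$, and vanishes for $t\ge T'$. We call any such $U$ a \emph{blow-up limit}. The set of blow-up limits is invariant under time translations and scaling.

\begin{theorem}\label{thm:reg}
Every blow-up limit is a smooth solution of the massless system on $\RR\times(\RR^3\setminus\{0\})$, and it satisfies \eqref{symbol}.
\end{theorem}

The proof is postponed to Section \ref{sec:reg}.

\subsection{Proof of Theorem \ref{thm:main}}
By Theorems \ref{thm:reg} and \ref{thm:rigid}, every blow-up limit vanishes for $x\ne0$. No non-zero element of $\HH^0_0$ is supported at a point, so every blow-up limit is zero.

We claim that \eqref{noconc} holds. If not, there are $\lambda_n\to\infty$, $t_n\in[0,T)$ and $x_n$ with $\omega_{\lambda_n}(u(t_n),x_n)\ge c>0$. On compact subintervals of $[0,T)$ the orbit is compact in $\HH_\sigma$, so necessarily $t_n\to T$. By Lemma \ref{lem:point}, $\lambda_nx_n$ is bounded. Taking $\mu_n=\lambda_n^{-1}$, we obtain a blow-up limit with $U(0)\ne0$, which is a contradiction.

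If $T<\infty$, Proposition \ref{prop:crit} shows that $u(t)$ converges in $\HH_\sigma$ as $t\to T$. Theorem \ref{thm:lwp}(i) then extends the solution, contrary to maximality. Thus $T=\infty$. The same proposition shows that (iii) implies (i). Free solutions tend to zero in $L^2_{\rm loc}$, so (i) implies (ii). Finally, (ii) implies (iii) because $\psi(t)$ is bounded in $L^2$.

\subsection{Proof of Corollary \ref{cor:rad}}
The symmetry is preserved by the flow, and the components of $u(t)$ contain only spherical harmonics of degree at most one. Thus $\|u(t)\|_{\HH_\sigma}\approx\|u(t)\|_{\HH_0}$. Conservation of charge gives \eqref{bdd}, and Theorem \ref{thm:main} applies.

\section{Further Notation and Preliminary Results}\label{sec:prelim}
We first split a function on the unit annulus into an outgoing and an incoming part. Assume that $0\le\mu\max\{1,M,m\}\le\frac12$, and let $\lambda\ge2$ be dyadic. Write
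\[
S^\mu(t)=\sum_{j=1}^4e^{-ith_j(D)}\pi_j(D),
\]
where the $h_j(\xi)$ are $\pm(|\xi|^2+\mu^2M^2)^{1/2}$ and $\pm(|\xi|^2+\mu^2m^2)^{1/2}$, and the $\pi_j$ are the spectral projections. Choose smooth functions $g_\pm$ with $g_++g_-=1$ and $g_\pm(s)=0$ for $\pm s\le-\frac12$. Define
\[
E^\mu_\pm=\sum_je_{\pm,j}(x,D)\pi_j(D),\qquad
e_{\pm,j}(x,\xi)=\zeta(|x|)\,\zeta\Big(\frac{|\xi|}\lambda\Big)\,g_\pm\Big(\frac{x\cdot\nabla h_j(\xi)}{|x||\nabla h_j(\xi)|}\Big).
\]
Then $E^\mu_++E^\mu_-=\zeta(|x|)P_\lambda$. The $e_{\pm,j}$ are rotation invariant symbols of order zero. Hence $E^\mu_\pm$ is bounded on $\HH^\mu_{\sigma_0}$, uniformly in $\lambda$ and $\mu$.

\begin{lemma}\label{lem:out}
Let $J$ be an interval and $s>0$. Let $v:J\to\HH^\mu_{\sigma_0}$ be bounded by $A$. Suppose that
\begin{equation}\label{incr}
\big\|\tilde\chi_R\big(v(t+h)-S^\mu(h)v(t)\big)\big\|_{s,R}\le K
\end{equation}
whenever $t,t+h\in J$, $R=1+|t|$ and $|h|\le\tau R$. Then for $t,t'\in J$ with $0\le\pm t\le\pm t'$,
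\[
\big\|E^\mu_\pm S^\mu(-t)v(t)-E^\mu_\pm S^\mu(-t')v(t')\big\|_{\HH^\mu_{\sigma_0}}\lesa_{s,K}\big(\lambda(1+|t|)\big)^{-s}.
\]
\end{lemma}
\begin{proof}
The two signs are symmetric, so consider $+$. The kernel of $E^\mu_+S^\mu(-t)$, $t\ge0$, is a sum of integrals in $\xi$ with phases $(x-y)\cdot\xi+th_j(\xi)$. On the support of $e_{+,j}$ we have $\frac12\le|x|\le2$, $\frac12\le|\nabla h_j|\le1$ and $x\cdot\nabla h_j\ge-\frac12|x||\nabla h_j|$. Therefore
\[
\tfrac14(1+t)\le|x+t\nabla h_j|\le2(1+t).
\]
Suppose that $R\le1+t\le2R$ and $y$ is in the support of $1-\tilde\chi_R$. Then $|y|\le\frac18(1+t)$ or $|y|\ge4(1+t)$, so the gradient of the phase has size $\gtrsim1+t+|y|$. Integrating by parts in $\xi$, we find that the kernel and all its derivatives are $O((\lambda(1+t+|y|))^{-N})$ for every $N$. Thus
\begin{equation}\label{negl}
\|E^\mu_+S^\mu(-t)(1-\tilde\chi_R)g\|_{\HH^\mu_{\sigma_0}}\lesa_N(\lambda R)^{-N}\|g\|_{\HH^\mu_{\sigma_0}}.
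\end{equation}

Now put $s_0=t$, $R_k=1+s_k$ and $s_{k+1}=\min\{s_k+\tau R_k,t'\}$, stopping when $t'$ is reached. The difference in the lemma is, up to sign, the sum of the terms
\[
E^\mu_+S^\mu(-s_{k+1})\big(v(s_{k+1})-S^\mu(s_{k+1}-s_k)v(s_k)\big).
\]
Insert $1=\tilde\chi_{R_k}+(1-\tilde\chi_{R_k})$ in front of the bracket. Since $E_+^\mu$ only sees frequencies $\approx\lambda$, the bounds \eqref{incr} and \eqref{negl} show that each term is $O((\lambda R_k)^{-s})$. The $R_k$ grow geometrically, and the lemma follows.
\end{proof}

The second result is the Carleman estimate. With $r=|x|$, let
\[
\|w\|_\kappa^2=\int_{\RR^{1+3}}r^{2\kappa-3}|w|^2\,dx\,dt.
\]

\begin{lemma}\label{lem:carl}
Let $\kappa\ge2$ and $\operatorname{dist}(\kappa,\ZZ)=\frac14$. If $w$ is smooth on $\{r>0\}$ and $\|w\|_\kappa+\|\p w\|_{\kappa+1}<\infty$, then
\[
\kappa\|w\|_\kappa+\|\p w\|_{\kappa+1}\le C\|\Box w\|_{\kappa+2},
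\]
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Cutting off dyadically in $r$ and then in $t$, we may assume that $w$ has compact support in $\{r>0\}$. Take the Fourier transform in $t$ and expand in spherical harmonics. It suffices to treat a single mode $e^{i\omega t}r^{-\kappa}z(s)Y_\ell$, where $s=\log r$. Put $a=\kappa-\frac12$ and $l=\ell+\frac12$. Then $-r^{\kappa+2}\Box w$ corresponds to
\[
g=Lz-2az',\qquad L=\p_s^2+a^2-l^2+\omega^2e^{2s}.
\]
In $L^2(ds)$ we have $\operatorname{Re}\lr{Lz,z'}=-\omega^2\|e^sz\|^2$, and so
\[
\|g\|^2=\|Lz\|^2+4a^2\|z'\|^2+4a\omega^2\|e^sz\|^2.
\]
On the other hand, $(a^2-l^2)\|z\|^2=\lr{Lz,z}+\|z'\|^2-\omega^2\|e^sz\|^2$. Combining the two identities gives
\[
|a^2-l^2|\,\|z\|^2\le\|g\|\|z\|+a^{-1}\|g\|^2.
\]
As $|a-l|\ge\frac14$, this implies $a\|z\|\lesa\|g\|$. It also implies $l\|z\|\lesa\|g\|$: this is clear if $l\le2a$, and otherwise $|a^2-l^2|\ge\frac34l^2$. Hence $(a+l)\|z\|+\|z'\|+|\omega|\|e^sz\|\lesa\|g\|$. Square this, sum over the harmonics and integrate in $\omega$.
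\end{proof}

\section{Regularity of blow-up limits}\label{sec:reg}
We now prove Theorem \ref{thm:reg}. The idea is that each high frequency wave on an annulus escapes to infinity, in the future or in the past, without meeting the line $x=0$. Along the way the nonlinear terms are smoothing, and in the limit nothing arrives at infinity.

Let $U$ be a blow-up limit, with $u_n$, $T_n$ and $T'$ as in Section \ref{sec:proof}. Let $t,t+h<T'$ and $|h|\le\tau R$. By \eqref{fsp} for $u_n$, and Proposition \ref{prop:ext}(iii) applied to $\chi_Ru_n(t)$ and $\chi_RU(t)$,
\begin{equation}\label{limfsp}
\tilde\chi_R\big(U(t+h)-S^0(h)U(t)\big)=\lim_{n\to\infty}\tilde\chi_R\,\mc N^{\mu_n}(h)\big(\chi_RU(t)\big)
\end{equation}
in distributions.

\subsection{Absence of radiation}
Suppose that $T'>0$, and fix $\lambda\ge2$. We claim that, in distributions,
\begin{equation}\label{norad}
\lim_{t\uparrow T'}E^0_+S^0(-t)U(t)=0,\qquad\lim_{t\to-\infty}E^0_-S^0(-t)U(t)=0.
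\end{equation}
If $T'<\infty$, the first statement follows from weak continuity and $U(T')=0$.

Suppose that $T'=\infty$. Let $u_+\in\HH_\sigma$ be a weak limit of $S(-t)u(t)$ along some sequence $t\uparrow T$. By \eqref{fsp} and Proposition \ref{prop:ext}(i), Lemma \ref{lem:out} applies to $u_n$ with $s=\eps$, uniformly in $n$. Observe that
\[
S^{\mu_n}(-t')u_n(t')=\Lambda_{\mu_n}S(t_n)\,S(-t_n-\mu_nt')u(t_n+\mu_nt').
\]
Let $t_n+\mu_nt'\uparrow T$ along the chosen sequence, with $n$ fixed. For $0\le t<T_n$ we obtain
\[
\big\|E^{\mu_n}_+S^{\mu_n}(-t)u_n(t)-E^{\mu_n}_+\Lambda_{\mu_n}S(t_n)u_+\big\|_{\HH^{\mu_n}_{\sigma_0}}\lesa(1+t)^{-\eps}.
\]
The second term only involves the frequencies $\approx\lambda/\mu_n$ of the fixed function $u_+$, so it tends to zero in norm as $n\to\infty$. Hence $\|E^0_+S^0(-t)U(t)\|_{\HH^0_{\sigma_0}}\lesa(1+t)^{-\eps}$, which proves the first part of \eqref{norad}. The second part follows in the same way, with $t'=-t_n/\mu_n$ and with $u(0)$ in place of $u_+$.

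\subsection{Proof of Theorem \ref{thm:reg}}
Let $K_s=\sup\|\chi_RU(t)\|_{s,R}$, where $\mu=0$ and the supremum is over all blow-up limits $U$, all $t\in\RR$ and all $R>0$. Then $K_0<\infty$. We show that $K_s<\infty$ implies $K_{s+\eps/2}<\infty$.

Let $T'>0$. By \eqref{limfsp} and Proposition \ref{prop:ext}(ii), $U$ satisfies \eqref{incr} on $(-\infty,T')$ with $\mu=0$ and exponent $s+\eps$. Apply Lemma \ref{lem:out} with $t=0$, and let $t'\uparrow T'$ and $t'\to-\infty$ respectively. By \eqref{norad} and lower semicontinuity of the norm, $\|E^0_\pm U(0)\|_{\HH^0_{\sigma_0}}\lesa\lambda^{-s-\eps}$. Adding the two bounds,
\[
\|\zeta(|x|)P_\lambda U(0)\|_{\HH^0_{\sigma_0}}\lesa\lambda^{-s-\eps},\qquad\lambda\ge2.
\]
This is trivially true if $T'\le0$. It thus holds uniformly for all blow-up limits, and in particular for the dilates of $U$. Finitely many dyadic dilates of $\zeta(|x|)$ sum to $1$ on $\mc A_1$, so
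\[
\|\chi P_\lambda U(0)\|_{\HH^0_{\sigma_0}}\lesa\lambda^{-s-\eps}.
\]
Unless $\lambda\approx\lambda'$, the operator $P_{\lambda'}\chi P_\lambda$ has norm $O(\max\{\lambda,\lambda'\}^{-N})$ for every $N$. It follows that $\|\chi U(0)\|_{s+\eps/2,1}\lesa1$. By invariance under time translations and scaling, $K_{s+\eps/2}<\infty$.

Thus $K_s<\infty$ for all $s$, and $f=\chi_RU(t)$ is smooth. By Proposition \ref{prop:ext}(ii), the solutions $S^{\mu_n}(h)f+\mc N^{\mu_n}(h)f$ are bounded in every Sobolev space. A subsequence converges to a smooth solution of the massless system. By \eqref{limfsp}, this solution agrees with $U(t+h)$ on $\{R/8<|x|<8R\}$ as long as $t+h<T'$. Hence $U$ is a smooth solution for $t<T'$ and $x\ne0$.

The Sobolev embedding and scaling give \eqref{symbol} for the spatial derivatives of $\psi$, $\phi$ and $\p_t\phi$. The equations give it for the remaining derivatives. If $T'$ is finite, then $U(T')=0$, and by the equations all derivatives of $U$ tend to zero as $t\uparrow T'$. So $U$ is a smooth solution across $t=T'$ as well. This completes the proof.

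\section{Rigidity for the massless system}\label{sec:rigid}
In this section we prove Theorem \ref{thm:rigid}, and $u$ denotes the pair $(\psi,\phi)$. Fix the constants $C_\alpha$ and a bound for the $L^2\times L^3$ norm, and let $\mc C$ be the set of all solutions obeying these bounds. Implicit constants may depend on $\mc C$. The set $\mc C$ is invariant under time translations and scaling. It is compact in $C^\infty_{\rm loc}(\{r>0\})$, by the Arzel\`a-Ascoli theorem and Fatou's lemma.

Squaring the Dirac operator, we see that every $u\in\mc C$ satisfies
\begin{equation}\label{sq}
\Box u=G(u):=\big((i\gamma\cdot\p\phi-\phi^2)\psi,\ \overline\psi\psi\big).
\end{equation}
For a pair $v=(v_1,v_2)$ define the scale-invariant quantities
\[
|v|_*=r^{\frac32}(|v_1|+r|\p v_1|)+r(|v_2|+r|\p v_2|),\qquad
|v|_{**}=r^{\frac72}|v_1|+r^3|v_2|.
\]
If $|u|_*,|v|_*\lesa\eta\le1$ at a point, then at that point
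\begin{equation}\label{lip}
|G(u)-G(v)|_{**}\lesa\eta\,|u-v|_*.
\end{equation}
We exclude three special types of solutions, and then reduce the general case to them.

\subsection{Stationary solutions}
\begin{lemma}\label{lem:static}
If $u\in\mc C$ is independent of $t$, then $u=0$.
\end{lemma}
\begin{proof}
Let $\mc D=-i\sum_{j=1}^3\gamma^0\gamma^j\p_j$ and $\rho=\overline\psi\psi$. Away from the origin,
\[
\mc D\psi=\phi\gamma^0\psi,\qquad-\Delta\phi=\rho.
\]
Both equations hold in distributions on $\RR^3$. Indeed, the errors from cutting out a ball $B_R$ are $O(R^{1/2}\|\psi\|_{L^2})$ and $O(\|\phi\|_{L^3(B_{2R})})$, and these vanish as $R\to0$.

The kernel of $\mc D^{-1}$ is $O(|x|^{-2})$. By the Hardy-Littlewood-Sobolev inequality, the operator $\mc K=\mc D^{-1}\mathbf 1_{B_R}\phi\gamma^0$ has norm at most $\frac12$ on both $L^2$ and $L^8$ if $R$ is small. Let $\varphi$ be a smooth cutoff supported in $B_R$ and equal to $1$ near $0$. Then $(1-\mc K)(\varphi\psi)=\mc D^{-1}[\mc D,\varphi]\psi\in L^2\cap L^8$, so $\varphi\psi\in L^8$. Elliptic regularity now shows that $\psi$ and $\phi$ are smooth at the origin.

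By \eqref{symbol}, the integrands below are $O(r^{-4})$ at infinity, and the boundary terms vanish. The operator $X=x\cdot\nabla+\frac32$ is skew-adjoint and $[\mc D,X]=\mc D$. Therefore
\[
\int|\nabla\phi|^2=\int\phi\rho=\lr{\mc D\psi,\psi}=2\operatorname{Re}\lr{\mc D\psi,X\psi}
=\int\phi\,(x\cdot\nabla\rho+3\rho)=\int\Delta\phi\;x\cdot\nabla\phi=\frac12\int|\nabla\phi|^2.
\]
Thus $\phi=0$. Then $\mc D\psi=0$ and $\psi\in L^2$, so $\psi=0$.
\end{proof}

\subsection{Solutions which are small outside a cylinder}
\begin{proposition}\label{prop:cyl}
There is $\eta>0$ such that, if $u\in\mc C$ and $|u|_*\le\eta$ on $\RR\times\{r\ge R\}$ for some $R>0$, then $u=0$.
\end{proposition}
\begin{proof}
By scaling we take $R=1$. Let $k\in\frac14+\NN$ be large. It is fixed in Step 2, depending only on $\mc C$, and $\eta$ is then chosen in terms of $k$.

\smallskip
\noindent\textbf{Step 1: decay of the time derivative.}
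We show that
\begin{equation}\label{decay}
\sup_{t\in\RR}\int_{r\ge2}r^{2k-3}|\p_tu(t,x)|_*^2\,dx<\infty.
\end{equation}
Constants in this step may depend on $k$. Let $L_1$ be a Fourier multiplier in $t$ whose symbol is smooth, real and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $L_\nu$ be its dilate to frequency $\nu$, and put $Q_\nu=1-L_\nu$. For every $N$, the operator $Q_\nu$ equals $\nu^{-N}\p_t^N$ composed with convolution by a measure of mass $O_N(1)$. Hence \eqref{symbol} gives
\begin{equation}\label{apriori}
|Q_\nu u|_*\lesa_N\lr{\nu r}^{-N}.
\end{equation}
For $0<\nu\le1$ let $\vartheta_\nu(t)=\lr{\nu^2t}^{-1}$, so that $\|\vartheta_\nu\|_{L^2}\approx\nu^{-1}$, and define
\[
\mc E(\nu)=\nu\,\big\|\mathbf 1_{r\ge2}\,\vartheta_\nu|Q_\nu u|_*\big\|_k.
\]
By \eqref{apriori}, $\mc E(\nu)\lesa\nu^{-k}$.

Since $G$ is a polynomial of degree three, $G(L_{\nu/8}u)$ has time frequencies in $[-\frac34\nu,\frac34\nu]$, and is annihilated by $Q_\nu$. Therefore
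\begin{equation}\label{high}
\Box Q_\nu u=Q_\nu\big(G(u)-G(L_{\nu/8}u)\big).
\end{equation}
For $r\ge1$ we have $|L_{\nu/8}u|_*\lesa\eta$, so by \eqref{lip} the $|\cdot|_{**}$ size of the bracket is $O(\eta|Q_{\nu/8}u|_*)$. Moreover, $Q_\nu$ is uniformly bounded on $L^2(\vartheta_\nu^2dt)$.

Let $\varphi(r)$ be smooth, with $\varphi=0$ for $r\le1$ and $\varphi=1$ for $r\ge2$. Apply Lemma \ref{lem:carl} to the two components of $\varphi\vartheta_\nu Q_\nu u$, with $\kappa=k+\frac32$ and $\kappa=k+1$ respectively. The region $1\le r\le2$ contributes $O(\nu^{-1})$. We also have $|\vartheta_\nu'|\lesa\nu^2\vartheta_\nu$, $|\vartheta_\nu''|\lesa\nu^4\vartheta_\nu$ and $\vartheta_\nu\le\vartheta_{\nu/8}$. Using \eqref{high}, we obtain
\[
\mc E(\nu)\lesa1+\eta\,\mc E(\nu/8)+\nu\,\big\|\mathbf 1_{r\ge2}(\nu^2r+\nu^4r^2)\vartheta_\nu|Q_\nu u|_*\big\|_k.
\]
For a small constant $c$, the part of the last term with $\nu^2r\le c$ can be absorbed on the left. Where $\nu^2r>c$ we have $\nu r\ge(cr)^{1/2}$, so by \eqref{apriori} that part is $O(1)$. Thus
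\[
\mc E(\nu)\le C+C\eta\,\mc E(\nu/8).
\]
Choose $\eta$ so that $C\eta8^k\le\frac12$. Iterating $j$ times and using $\mc E(8^{-j}\nu)\lesa8^{jk}\nu^{-k}$, we get $\mc E(\nu)\le2C+O(2^{-j}\nu^{-k})$. Hence $\mc E(\nu)\le2C$ for all $0<\nu\le1$.

For dyadic $\nu\le1$, let $v_\nu=Q_{\nu/2}u-Q_\nu u$. Then $\p_tv_\nu=\p_tL_{2\nu}v_\nu$, and the kernel of $\p_tL_{2\nu}$, divided by $\vartheta_\nu$, has $L^2$ norm $O(\nu^{3/2})$. By the Cauchy-Schwarz inequality,
\[
\Big(\int_{r\ge2}r^{2k-3}|\p_tv_\nu(0,x)|_*^2\,dx\Big)^{\frac12}\lesa\nu^{\frac12}\big(\mc E(\nu)+\mc E(\nu/2)\big)\lesa\nu^{\frac12}.
\]
Since $\p_tL_\nu u\to0$ as $\nu\to0$, we have $\p_tu=Q_1\p_tu+\sum_{\nu\le1}\p_tv_\nu$. The first term decays rapidly in $r$, as in \eqref{apriori}. This bounds the integral in \eqref{decay} at $t=0$. The bound is uniform under time translations of $u$, so \eqref{decay} follows.

\smallskip
\noindent\textbf{Step 2: the time derivative vanishes.}
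Let $w=(w_1,w_2)=\p_tu$. Differentiating \eqref{sq} and using \eqref{symbol}, we find that on all of $\{r>0\}$,
\[
r^{\frac72}|\Box w_1|\le C_*\big(r^{\frac32}|w_1|+r|w_2|+r^2|\p w_2|\big),\qquad
r^3|\Box w_2|\le C_*r^{\frac32}|w_1|,
\]
where $C_*$ depends only on $\mc C$. Put $k'=k-2$ and
\[
X_\nu=\|\vartheta_\nu r^{\frac32}w_1\|_{k'},\qquad Y_\nu=\big\|\vartheta_\nu(r|w_2|+r^2|\p w_2|)\big\|_{k'}.
\]
By \eqref{decay}, and since $|w|_*\lesa r^{-1}$ near $r=0$, the norms $\|\vartheta_\nu r^j|w|_*\|_{k'}$ are $O(\nu^{-1})$ for $j=0,1,2$. We may therefore apply Lemma \ref{lem:carl} to $\vartheta_\nu w_1$ and $\vartheta_\nu w_2$, with $\kappa=k'+\frac32$ and $\kappa=k'+1$. The terms containing derivatives of $\vartheta_\nu$ are $O(\nu^2\cdot\nu^{-1})$. With $C_{**}$ independent of $k$, we get
\[
k'X_\nu\le C_{**}(X_\nu+Y_\nu)+O(\nu),\qquad Y_\nu\le C_{**}X_\nu+O(\nu).
\]
Fix $k$ so that $k'>C_{**}(1+C_{**})+2$. Then $X_\nu+Y_\nu=O(\nu)$. As $\nu\to0$ we have $\vartheta_\nu\uparrow1$, and therefore $w=0$. Lemma \ref{lem:static} now gives $u=0$.
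\end{proof}

\subsection{Solutions whose spinor is supported in a light cone}
\begin{proposition}\label{prop:cone}
If $u\in\mc C$ and $\psi(0)=0$, then $u=0$.
\end{proposition}
\begin{proof}
By local conservation of charge, $\psi=0$ for $r\ge|t|$. We show that $\psi=0$ in the backward cone, using only \eqref{symbol} and the inequality $|\Box\psi|\lesa r^{-2}|\psi|$. The forward cone is treated in the same way.

Let $p=t-r$ and $q=t+r$, so that the backward cone is $\{p<q<0\}$. Taylor's formula in $t$ and \eqref{symbol} show that, in this cone and for all $N\ge0$,
\begin{equation}\label{taylor}
|\p^\alpha\psi|\lesa_{\alpha,N}|q|^Nr^{-\frac32-|\alpha|-N}.
\end{equation}
Keeping the angular variable fixed, make the conformal change of variables
\[
\tilde p=\frac1{1-p},\qquad\tilde q=\frac1{1-q},\qquad\tilde t=\frac{\tilde q+\tilde p}2,\qquad\tilde r=\frac{\tilde q-\tilde p}2=\frac r{(1-p)(1-q)}.
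\]
It maps the cone onto the bounded set $\{0<\tilde p<\tilde q<1\}$. Define $\tilde\psi$ on this set by $\tilde r\tilde\psi=r\psi$, and extend it by zero. We have
\[
r^3\Box\psi=(4r^2\p_p\p_q-\Delta_{\sph^2})(r\psi),\qquad r^2\p_p\p_q=\tilde r^2\p_{\tilde p}\p_{\tilde q}.
\]
Hence $|\Box\tilde\psi|\lesa\tilde r^{-2}|\tilde\psi|$ inside the bounded set.

We check the regularity of $\tilde\psi$ at the boundary. Note that $1-q\le\tilde r^{-1}$, $r^{-1}\le\tilde r^{-1}$ and $1-p\le r/\tilde r$. Together with \eqref{taylor}, this shows that every expression $(1-p)^a(1-q)^br^c|\p^\alpha\psi|$, $a,b\ge0$, is bounded by a multiple of a power of $\tilde r^{-1}$. Consequently every derivative of $\tilde\psi$ is $O(\tilde p\,\tilde r^{-N'})$, with $N'$ depending on its order. Also, $\tilde\psi$ vanishes to infinite order at $\tilde q=1$. Thus $\tilde\psi$ is smooth for $\tilde r>0$, has bounded support, and satisfies the hypothesis of Lemma \ref{lem:carl} for all large $\kappa$. That lemma gives $\kappa\|\tilde\psi\|_\kappa\lesa\|\tilde\psi\|_\kappa$ with a constant independent of $\kappa$. Therefore $\tilde\psi=0$.

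We have shown that $\psi=0$. Then $(0,c\phi)\in\mc C$ for $0<c\le1$, and for small $c$ this solution satisfies the hypothesis of Proposition \ref{prop:cyl}. Hence $\phi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
Suppose that $u\in\mc C$ is not zero, and let $\eta$ be as in Proposition \ref{prop:cyl}. Put
\[
a_u(t,r)=\sup_{|x|=r}|u(t,x)|_*,\qquad\Omega=\{(t,r):a_u(t,r)>\eta\}.
\]
By that proposition, $\Omega$ is not empty.

We claim that there is $K$ such that, for every $(t,r)\in\Omega$, some $(t',r')\in\Omega$ satisfies
\[
r'\ge2r,\qquad|t'-t|+r'\le Kr.
\]
Otherwise, for each $K\in\NN$ pick a point of $\Omega$ where this fails, and move it to $(0,1)$ by a time translation and scaling. A subsequence of the resulting solutions converges to some $v\in\mc C$ with $a_v(0,1)\ge\eta$, and with $a_v(t,r)\le\eta$ for all $t\in\RR$ and $r\ge2$. This contradicts Proposition \ref{prop:cyl}.

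After a time translation, the claim yields points $(t_j,r_j)\in\Omega$ with $t_0=0$, $r_{j+1}\ge2r_j$ and
\[
|t_j|\le K\sum_{i<j}r_i\le Kr_j.
\]
Consider the rescaled solutions $\big(r_j^{3/2}\psi(r_jt,r_jx),\,r_j\phi(r_jt,r_jx)\big)$. Along a subsequence they converge to some $v\in\mc C$, and $t_j/r_j\to t_*$. Then $a_v(t_*,1)\ge\eta$, so $v\ne0$. On the other hand, $\psi(0)\in L^2$ and $r_j\to\infty$, so for every $c>0$,
\[
\int_{|x|>c}r_j^3|\psi(0,r_jx)|^2dx=\int_{|x|>cr_j}|\psi(0,x)|^2dx\to0.
\]
Thus the spinor component of $v$ vanishes at $t=0$, and Proposition \ref{prop:cone} gives $v=0$. This contradiction proves Theorem \ref{thm:rigid}, and completes the proof of Theorem \ref{thm:main}.

\end{document}
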